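# Almost-optimal complexity for the high-frequency Helmholtz exterior Neumann problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Helmholtz exterior Neumann problem for a smooth nontrapping obstacle in $\mathbb R^d$, $d\ge2$, at large wavenumber $k$. We prove that, for all $\varepsilon,M>0$, the boundary values of the solution can be computed with error $k^{-M}$ in $O(k^{d-1+\varepsilon})$ operations, set-up included. The exponent $d-1$ cannot be lowered, and the cost is almost a full power of $k$ below the number of unknowns in a volume discretisation. No convexity is assumed, and the data may be any function oscillating at frequency $\lesssim k$. The same bound holds for sound-soft plane-wave scattering, and for trapping obstacles whose cut-off resolvent is polynomially bounded in a strip.

## 1 Introduction

### 1.1 Motivation, and informal account of the results

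A Helmholtz solution with wavenumber $k$ is resolved by about $k^d$ unknowns in a volume, but by about $k^{d-1}$ unknowns on the boundary $\Gamma$ of an obstacle. Fast multipole and directional methods [Ro, EY1] apply a boundary-integral operator in time almost proportional to $k^{d-1}$. Whether the integral equation can also be *solved* in this time depends on the number of iterations. This is a principal reason for studying condition numbers at high frequency; see [CGLS, BSW, BT, GMS] and their references.

For the Neumann problem, Galkowski, Marchand, and Spence [GMS] proved that the regularised combined-field operator has condition number $O(k^{11/12}\log k)$ for smooth nontrapping obstacles, and $O(k^{1/3})$ when $\Gamma$ has positive curvature. Even if a discretisation inherits the first bound, conjugate gradients on the normal equations then guarantee only a cost of about $k^{d-1/12}$. Almost all of the advantage of working on $\Gamma$ is lost.

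In this paper we prove that the advantage can be kept: the problem can be solved in $O(k^{d-1+\varepsilon})$ operations for every smooth nontrapping obstacle (Theorem 2.1). To our knowledge, no such bound was known for any method on this class of obstacles.

We do not try to improve the condition number. We continue the solution analytically in the wavenumber, through a hierarchy of damped problems. The problem with damping $\tau$ is solved about $\tau$ times, but we show that it involves only about $k^{d-1}/\tau$ unknowns, and that its operator can be applied at the corresponding cost.

### 1.2 The exterior Neumann problem

Let $\Omega^-\subset\mathbb R^d$ be bounded and open, with $C^\infty$ boundary $\Gamma$ and connected exterior $\Omega^+$. We scale so that $\operatorname{diam}\Gamma\le1$. The unit normal $n$ points into $\Omega^+$, and $\gamma^\pm,\partial_n^\pm$ are the traces from $\Omega^\pm$. Given $g$, let $u$ solve
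$$
\Delta u+k^2u=0\ \text{ in }\Omega^+,\qquad \partial_n^+u=g\ \text{ on }\Gamma,\qquad \partial_{|x|}u-\mathrm iku=o(|x|^{(1-d)/2}),
$$
and write $P_kg:=\gamma^+u$. Once $P_kg$ is known, Green's formula gives $u$ everywhere.

Fix constants $D_0,D_1,\dots$. We call $g$ *admissible* if $\|g\|_{C^m(\Gamma)}\le D_mk^m$ for all $m$. Sound-hard scattering of a plane wave $u^I=e^{\mathrm ik\hat a\cdot x}$ corresponds, after scaling, to the admissible data $-k^{-1}\partial_nu^I$.

### 1.3 Boundary-integral operators

For a complex wavenumber $\kappa$, let
$$
\Phi_\kappa(t):=\frac{\mathrm i}4\Big(\frac{\kappa}{2\pi t}\Big)^{d/2-1}H^{(1)}_{d/2-1}(\kappa t).
$$
Let $S_\kappa$, $K_\kappa$, $K'_\kappa$ be the operators on $\Gamma$ with kernels $\Phi_\kappa(|x-y|)$, $\partial_{n(y)}\Phi_\kappa(|x-y|)$, $\partial_{n(x)}\Phi_\kappa(|x-y|)$. Green's formula and the jump relations give, for $\operatorname{Im}\kappa\ge0$ and $\operatorname{Re}\kappa>0$,
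$$
(I-2K_\kappa)P_\kappa g=-2S_\kappa g. \tag{1.1}
$$
The operator on the left is singular at some real $\kappa$. We invert it only when $\operatorname{Im}\kappa\ge1$.

### 1.4 The model of computation

An *operation* is one of the following:

- an arithmetic operation, comparison or rounding of real numbers, or a memory access;
- an evaluation of an elementary function, of $H^{(1)}_{d/2-1}$ or $H^{(1)}_{d/2}$, or of $g$ at a point;
- an evaluation of a map in a fixed finite atlas of $\Gamma$, of $n$, or of the function that writes $\Gamma$ locally as a graph over a tangent plane.

The algorithm may use constants that depend on $\Gamma$. Everything that depends on $k$ is counted in its cost.

## 2 Statement of the main results

An obstacle is *nontrapping* if all generalised rays, in the sense of Melrose and Sjöstrand [MS], that start in a given ball leave it within a uniformly bounded time.

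**Theorem 2.1 (Almost-optimal complexity).** *Let $\Omega^-$ be $C^\infty$ and nontrapping, and let $\varepsilon,M>0$. There exist $C,k_0>0$ and a deterministic algorithm which, for every $k\ge k_0$ and every admissible $g$, uses at most $Ck^{d-1+\varepsilon}$ operations and returns $\tilde\phi$ with*
$$
\|\tilde\phi-P_kg\|_{L^2(\Gamma)}\le k^{-M}.
$$

The output is the list of coefficients of $\tilde\phi$ in the local Fourier expansion of §4.1.

**Theorem 2.2 (Lower bound).** *Let $M>d$ and let the $D_m$ be sufficiently large. For large $k$, any deterministic algorithm that achieves this error for all admissible $g$ needs at least $ck^{d-1}$ evaluations of $g$ in the worst case, where $c>0$ is independent of $k$.*

Nontrapping enters only through the following property. Let $R(\kappa):=(-\Delta-\kappa^2)^{-1}$ on $\Omega^+$, with the relevant boundary condition, and fix $\chi\in C_c^\infty(\mathbb R^d)$ equal to $1$ near $\overline{\Omega^-}$.

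**Assumption 2.3.** *There are $a>0$, independent of $k$, and $w=w(k)\in[k^{-a},1]$ such that $\chi R(\kappa)\chi$ extends holomorphically to a neighbourhood of the disc $|\kappa-(k+\mathrm i)|\le1+w$, with $L^2\to L^2$ norm at most $k^a$ on the disc.*

**Theorem 2.4 (General smooth obstacles).** *Let $\Gamma$ be $C^\infty$ and let $\varepsilon,M>0$.*

*(i) If Assumption 2.3 holds for the Neumann condition, then the conclusion of Theorem 2.1 holds with at most $Ck^{d-1+\varepsilon}/w$ operations.*

*(ii) If Assumption 2.3 holds for the Dirichlet condition, then, for every incident plane wave, the Neumann trace of the sound-soft total field can be computed with the same error and cost.*

Nontrapping obstacles satisfy the assumption with $w=1$ for both boundary conditions (Theorem 3.1). Unions of strictly convex bodies in $\mathbb R^3$ that satisfy Ikawa's conditions are trapping, but satisfy it for the Dirichlet condition with $w$ independent of $k$; see [Ik] and [Bu, §4].

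### 2.1 Discussion of the main results

#### 2.1.1 The rationale behind the algorithm

The following picture is for orientation only. A wave creeping along a concave part of $\Gamma$ reflects up to about $k^{1/3}$ times per unit length, while one application of $K_k$ accounts for one reflection. We therefore do not expect an iteration count independent of $k$. However, the waves that reflect often are almost tangent to $\Gamma$, and they occupy a small part of phase space.

Damping separates these waves from the others. At $\kappa=k+\mathrm i\tau$, only chords of length about $1/\tau$ or less matter, and such chords are almost tangent. Reducing the damping by a factor $k^\delta$ takes about $k^\delta\log k$ solves. Each of these involves a factor $k^\delta$ fewer unknowns, so all levels cost about the same.

#### 2.1.2 Comparison with earlier bounds

For the Dirichlet problem and nontrapping obstacles, the condition-number bound $O(k^{1/2}\log k)$ from [BSW, HT] leads to a cost of about $k^{d-1/2}$. For smooth strictly convex sound-soft obstacles, [GMuS] proves that $O(k^{1/3})$ GMRES iterations suffice. Iteration counts under trapping are studied in [MGSS], and the number of unknowns needed for accuracy in [GRS].

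Volume solvers such as [EY2] handle at least $k^d$ unknowns. So do time-domain boundary methods such as [ESM], once time steps are counted. Hybrid numerical-asymptotic methods [CGLS] can be much cheaper than $k^{d-1}$, but they need special data and geometries for which the phases are known.

#### 2.1.3 Origin of the ingredients

Using damped problems to solve undamped ones is the idea of shifted-Laplacian preconditioning [EVO]. The power-series recursion in §5 has the form used in convolution quadrature [Lu]. Damping of size $k^{1/3}$ appears in the regularisers of [AD]. Lemma 4.1 is a short-range version of estimates in [HT, Ga].

The butterfly algorithm is due to [MB]; see [CDY] for its interpolation form. The splitting into directions follows [SSS, EY1], and compression at complex wavenumbers is studied in [BLS].

The new points are the reduction of each damped problem to a shrinking band of tangential frequencies, the application of the reduced operator at a cost proportional to the size of the band, and the recursion that balances the two.

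#### 2.1.4 What is not proved

The constants grow as $\varepsilon\to0$, and we make no claim about performance at moderate $k$. We count operations on real numbers, not on bits. The smoothness of $\Gamma$ is used throughout.

### 2.2 Outline of the paper

§3 collects known tools. §4 proves the results about $K_\kappa$, §5 constructs the recursion, and §6 proves the main results.

**Notation.** We fix $\delta\in(0,1/100)$ and take $k$ large. Constants may depend on $\Gamma,\delta,a$, the $D_m$, and the required accuracy, but not on $k$ or $\kappa$. We write $X\lesssim Y$ if $X\le CY$. We write $X\lessapprox Y$ if $X\lesssim k^{c\delta}Y$, where $c$ depends *only on $d$*.

A quantity is *negligible* if it is $O(k^{-m})$ for every $m$. An operator *can be applied at cost $\lessapprox X$* if, for every $m$, some routine of cost $\lessapprox X$ applies it with error at most $k^{-m}$ times the norm of the input. Sorting and searching cost logarithmic factors, which this notation absorbs.

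## 3 Recap of existing results about resolvents, kernels, and fast summation

**Theorem 3.1 ([Va, MS]; see also [TZ]).** *Let $\Omega^-$ be $C^\infty$ and nontrapping, with the Dirichlet or Neumann condition. There exists $k_0$ such that $\chi R(\kappa)\chi$ extends holomorphically to $\{\operatorname{Re}\kappa>k_0,\ |\operatorname{Im}\kappa|<4\}$, with norm $O(|\kappa|^{-1})$.*

With $t=|x-y|$, the kernels of $K_\kappa$ and $S_\kappa$ are
$$
\big((x-y)\cdot n(y)\big)\,t^{-d}e^{\mathrm i\kappa t}m_1(\kappa t)\qquad\text{and}\qquad t^{2-d}e^{\mathrm i\kappa t}m_0(\kappa t). \tag{3.1}
$$
By standard Hankel-function asymptotics, $|(z\partial_z)^jm_1(z)|\le C_j(1+|z|)^{(d-1)/2}$ for $|\arg z|\le\pi/4$. The same holds for $m_0$ with an extra factor $1+|\log|z||$. Since $\Gamma$ is smooth,
$$
|(x-y)\cdot n(y)|\lesssim|x-y|^2\qquad\text{for } x,y\in\Gamma. \tag{3.2}
$$

The next bound is of the type introduced in [BH].

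**Lemma 3.2.** *If $|\kappa-k|\le k/2$ and $\operatorname{Im}\kappa>0$, then $I-2K_\kappa$ and $I+2K'_\kappa$ are invertible on $L^2(\Gamma)$, with inverses bounded by $Ck^c(1+1/\operatorname{Im}\kappa)^2$.*

*Proof.* On both $\Omega^+$ and $\Omega^-$,
$$
\big|\|\nabla v\|^2-\kappa^2\|v\|^2\big|\ge\frac{\operatorname{Im}\kappa}{|\kappa|}\big(\|\nabla v\|^2+|\kappa|^2\|v\|^2\big).
$$
The interior and exterior Dirichlet and Neumann problems thus have solution operators bounded by a power of $k$ times $1+1/\operatorname{Im}\kappa$.

Suppose $(\frac12I-K_\kappa)\phi=f$ in $H^{1/2}(\Gamma)$. The double-layer potential $v$ of $\phi$ satisfies $\gamma^-v=-f$, $\partial_n^+v=\partial_n^-v$, and $\phi=\gamma^+v-\gamma^-v$. One interior Dirichlet solve and one exterior Neumann solve therefore bound $\phi$. Since $K_\kappa$ is compact, this proves the result on $H^{1/2}(\Gamma)$.

The Laplace double-layer operator $K_0$ has order $-1$, and the kernel of $K_\kappa-K_0$ has an integrable gradient of polynomial size in $k$. Hence $K_\kappa:L^2\to H^{1/2}$ is polynomially bounded. The result on $L^2$ follows from $(I-2K_\kappa)^{-1}=I+2(I-2K_\kappa)^{-1}K_\kappa$. Exchanging $\Omega^+$ and $\Omega^-$ treats $I+2K_\kappa$, whose transpose is $I+2K'_\kappa$. ∎

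Say that a smooth $f$, supported in a fixed bounded set, *has frequency $\mu$* if $|\partial^\alpha f|\le C_\alpha k^{C}\mu^{|\alpha|}$ for all $\alpha$. Here $\mu\ge1$ is polynomially bounded in $k$. Integration by parts and Poisson summation give the following.

**Lemma 3.3.** *If $f$ has frequency $\mu$, then $(1+|\xi|)^m\hat f(\xi)$ is negligible on $|\xi|\ge k^\delta\mu$, for every $m$. The trapezoidal rule with spacing at most $(k^\delta\mu)^{-1}$ computes $\int f$ with negligible error.*

We include a proof of the version of the butterfly algorithm that we need.

**Lemma 3.4 (Butterfly summation).** *Let $\Psi$ be real and $a_0$ complex, both smooth on $[-1,1]^{d-1}\times[-1,1]^{d-1}$ and computable in $O(1)$ operations. Assume that $|\partial^\alpha\Psi|\le C_\alpha$, $|\partial^\alpha a_0|\le C_\alpha k^C$, and $1\le\Lambda\le k^2$. Given $\nu$ source and target points in total, the sums*
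$$
\sum_Ye^{\mathrm i\Lambda\Psi(X,Y)}a_0(X,Y)f_Y
$$
*can be computed at all targets $X$, with error $k^{-m}\sum|f_Y|$ for any fixed $m$, at cost $\lessapprox\nu+\Lambda^{d-1}$.*

*Proof.* Let $b=\lceil k^\delta\rceil$ and let $L$ be the least integer with $b^L\ge\Lambda$, so that $L\lesssim1$. At level $l\in\{1,\dots,L+1\}$, divide the target cube into cubes $A$ of side $2b^{-l}$, and the source cube into cubes $B$ of side $2b^{l-L-1}$ with centres $Y_B$. Each level has $\lessapprox\Lambda^{d-1}$ pairs $(A,B)$. For $X\in A$ put
$$
u_{AB}(X):=\sum_{Y\in B}e^{\mathrm i\Lambda(\Psi(X,Y)-\Psi(X,Y_B))}a_0(X,Y)f_Y .
$$
All $X$-derivatives of the exponent are $O(b^{l-1})$. Tensor-product interpolation on $A$ with $p$ nodes in each direction therefore has error $\lesssim k^Cb^{-p}\sum_{Y\in B}|f_Y|$.

At level $1$, compute the nodal values directly, at cost $\lessapprox\nu+\Lambda^{d-1}$. If $(A',B')$ has level $l+1$ and $A\supset A'$ has level $l$, then
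$$
u_{A'B'}(X)=\sum_{B\subset B'}e^{\mathrm i\Lambda(\Psi(X,Y_B)-\Psi(X,Y_{B'}))}u_{AB}(X).
$$
Evaluate this at the nodes of $A'$ by interpolation, at cost $\lessapprox1$ per pair. At level $L+1$ the cube $B$ contains all sources, and a final interpolation gives the sums.

Each level multiplies the error, measured relative to $\sum_{Y\in B}|f_Y|$, by a constant depending only on $p$ and $d$, and adds $O(k^Cb^{-p})$. It remains to take $p$ large. ∎

## 4 New results about boundary-integral operators at complex wavenumber

Set
$$
\ell:=k^{-1/3-\delta},\qquad\tau_j:=k^{j\delta},\qquad\kappa_j:=k+\mathrm i\tau_j\qquad(0\le j\le J),
$$
where $J$ is the least integer with $J\delta\ge\frac13+2\delta$. Then
$$
k\ell^3=k^{-3\delta},\qquad\tau_J\ell\ge k^\delta,\qquad\tau_J\le k^{1/3+3\delta}. \tag{4.1}
$$
Throughout this section, $\kappa$ lies in $\mathcal D:=\{|\kappa-k|\le2\tau_J,\ \operatorname{Im}\kappa\ge-2\}$.

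### 4.1 A local Fourier frame

Using grids in the atlas, choose $O(\ell^{1-d})$ points $x_p\in\Gamma$ such that the balls $B(x_p,\ell)$ cover $\Gamma$ and the balls $B(x_p,10\ell)$ have bounded overlap. Choose real functions $\psi_p$ supported in $B(x_p,2\ell)$, with $\sum\psi_p^2=1$ on $\Gamma$ and $|\partial^\alpha\psi_p|\lesssim\ell^{-|\alpha|}$. Near $x_p$, parametrise $\Gamma$ by
$$
X_p(u)=x_p+E_pu+h_p(u)n_p .
$$
Here $n_p=n(x_p)$, the map $E_p:\mathbb R^{d-1}\to T_{x_p}\Gamma$ is a linear isometry, and $h_p$ vanishes to second order at $0$. Let $W_p(u)\,du$ be surface measure. For $\xi\in\Xi:=\frac{\pi}{10\ell}\mathbb Z^{d-1}$, define
$$
e_{p,\xi}(X_p(u)):=(20\ell)^{(1-d)/2}\,\psi_p(X_p(u))\,W_p(u)^{-1/2}e^{\mathrm i\xi\cdot u}.
$$
Let $\mathcal H$ be the space of square-summable sequences indexed by $(p,\xi)$, and let $Tf:=(\langle f,e_{p,\xi}\rangle)$. Parseval's identity gives $T^*T=I$ on $L^2(\Gamma)$.

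Take $\chi_0\in C_c^\infty((\frac12,2))$ with $\sum_{r\in2^{\mathbb Z}\ell}\chi_0(t/r)=1$ for $t>0$. Let $K^r$ be the operator whose kernel is that of $K_\kappa$ multiplied by $\chi_0(|x-y|/r)$. Then
$$
2TK_\kappa T^*=N+F,\qquad N:=2\sum_{r<\ell}TK^rT^*,\qquad F:=\sum_{\ell\le r\le2}F^r,\qquad F^r:=2TK^rT^*.
$$
The proofs of the next three lemmas apply without change to $K'_\kappa$. Those of Lemmas 4.2 and 4.3 also apply to $S_\kappa$.

### 4.2 Short chords

Let $x=X_p(u)$ and $y=X_p(u-z)$, with $|u|,|z|\lesssim\ell$. Call $b(u,z)$ *tame* if $|\partial_u^\alpha\partial_z^\beta b|\lesssim\ell^{-|\alpha|}|z|^{-|\beta|}$ for all $\alpha,\beta$. By Taylor's theorem,
$$
|x-y|=|z|(1+\ell^2b_1),\qquad(x-y)\cdot n(y)=|z|^2b_2,
$$
with $b_1,b_2$ tame. Since $k|z|\ell^2\lesssim1$, the factor $\exp(\mathrm i|z|\ell^2b_1\operatorname{Re}\kappa)$ is tame. So is $\exp(-|x-y|\operatorname{Im}\kappa)$, uniformly on $\mathcal D$. By (3.1), for $r<\ell$ the kernel of $K^r$ is therefore
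$$
r^{2-d}(1+kr)^{(d-1)/2}\,e^{\mathrm i|z|\operatorname{Re}\kappa}\,b_r(u,z), \tag{4.2}
$$
where $b_r$ is tame and vanishes unless $|z|\sim r$.

**Lemma 4.1.** $\|N\|\lesssim k^{-3\delta/2}$.

*Proof.* By bounded overlap, it suffices to estimate $\psi_pK^r$ and sum over $r$. Expand $\psi_pb_r$ in a Fourier series in $u$, with period $20\ell$. The coefficients decay rapidly, so the problem reduces to convolution with (4.2) when $b_r=b(z/r)$. Here $b$ is supported in a fixed annulus and has bounded derivatives. Uniformly in $\beta\in\mathbb R^{d-1}$,
$$
\Big|\int e^{\mathrm i|z|\operatorname{Re}\kappa-\mathrm i\beta\cdot z}\,b(z/r)\,dz\Big|\lesssim r^{d-1}(1+kr)^{-(d-2)/2}.
$$
This is trivial if $d=2$ or $kr\le1$. Otherwise it follows from radial integration by parts when $|\beta|\le k/2$, and from stationary phase on the sphere when $|\beta|\ge k/2$. Hence $\|K^r\|\lesssim r(1+kr)^{1/2}$. The sum over $r<\ell$ is $\lesssim(k\ell^3)^{1/2}=k^{-3\delta/2}$. ∎

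**Lemma 4.2.** *Consider the rows and columns of $N$ whose frequency index has modulus at most $k^{1+7\delta}$. Up to a negligible error, each has $\lessapprox1$ nonzero entries, and these couple $(p,\xi)$ to $(q,\eta)$ only if*
$$
\big||\xi|-|\eta|\big|\lesssim k^{5\delta}/\ell .
$$
*For given $\kappa$, all of these columns can be computed, to any algebraic accuracy, at total cost $\lessapprox k^{d-1}$.*

*Proof.* Consider the column $(q,\eta)$. Only the $O(1)$ patches $p$ with $|x_p-x_q|\le5\ell$ contribute. In the coordinate $v$ of patch $p$, the phase of $e_{q,\eta}$ is
$$
\text{const}+\eta'\cdot v+(E_q\eta\cdot n_p)\,h_p(v),\qquad\eta':=E_p^{T}E_q\eta .
$$
Since $|E_q\eta\cdot n_p|\lesssim\ell|\eta|$, (4.1) shows that the last term has derivatives $O(k^{4\delta}\ell^{-|\alpha|})$, and that $||\eta'|-|\eta||\lesssim\ell^2|\eta|\le k^{4\delta}/\ell$.

Expand $e_{q,\eta}(X_p(v))=\sum_{\beta\in\Xi}c_\beta e^{\mathrm i\beta\cdot v}$ on $[-10\ell,10\ell]^{d-1}$. By Lemma 3.3, only the $\lessapprox1$ terms with $|\beta-\eta'|\lesssim k^{5\delta}/\ell$ matter, and their coefficients can be computed at cost $\lessapprox1$. Now
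$$
\langle K^re_{q,\eta},e_{p,\xi}\rangle=\sum_\beta c_\beta I^r_p(\xi,\beta),\qquad I^r_p(\xi,\beta):=\iint e^{\mathrm i(\beta-\xi)\cdot u}e^{-\mathrm i\beta\cdot z}B_p^r(u,z)\,du\,dz,
$$
where $B^r_p$ is (4.2) multiplied by $\psi_p$, Jacobian factors, and the normalising constant. Integrating by parts in $u$ shows that $\sum_{r<\ell}I_p^r(\xi,\beta)$ is negligible, and rapidly decaying, for $|\beta-\xi|\ge k^\delta/\ell$. This proves the claims about the structure of the columns. Exchanging $x$ and $y$ proves them for the rows.

It remains to tabulate $I^r_p(\xi,\beta)$ for $|\beta|\lesssim k^{1+7\delta}$ and $|\beta-\xi|\le k^\delta/\ell$. By Schur's test we may omit all $r<k^{-m'}$, with $m'$ large, which leaves $O(\log k)$ values of $r$. By Lemma 3.3, the trapezoidal rule needs $\lessapprox1$ nodes in $u$. It needs $\lessapprox(k\ell)^{d-1}$ nodes in $z$, with spacing comparable to $k^{-\delta}\min(r,k^{-1-7\delta})$.

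For each $u$-node, Lemma 3.4 with $\Psi=-X\cdot Y$ computes the $z$-sums for all $\beta$ at cost $\lessapprox(k\ell)^{d-1}$. There are $O(\ell^{1-d})$ patches and $\lessapprox k^{d-1}$ columns, so the total cost is $\lessapprox k^{d-1}$. ∎

### 4.3 Long chords

**Lemma 4.3.** *Let $\ell\le r\le2$.*

*(i) Up to a negligible operator, the nonzero entries of $F^r$ lie in the rows and columns with $\big||\xi|-k\big|\lesssim k^{1+4\delta}r$.*

*(ii) If $|\kappa-k|\,r\le3k^{2\delta}$, then $F^r$ can be applied at cost $\lessapprox k^{d-1}r$, after a precomputation of cost $\lessapprox k^{d-1}$.*

*Proof. Step 1: splitting into directions.* Take a set of directions $\omega\in S^{d-1}$ with spacing comparable to $r$. Take a partition of unity $(b_\omega)$ on $S^{d-1}$, with $b_\omega$ supported within $r/10$ of $\omega$ and with derivatives $O(r^{-|\alpha|})$. Let $K^{r,\omega}(x,y)$ be the kernel of $K^r$ multiplied by $b_\omega\big((x-y)/|x-y|\big)$.

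By (3.2) and $\ell\le r$, the support of this kernel meets patch $p$, in either variable, only if $|\omega\cdot n_p|\le C_0r$. Call such a pair $(p,\omega)$ *active*. Each patch belongs to $O(r^{2-d})$ active pairs. Testing all pairs once costs $O(\ell^{2-2d})\lesssim k^{d-1}$.

*Step 2: frequency localisation.* Put $\omega_p:=E_p^T\omega$ and $\mu:=k^{1+3\delta}r$. By (4.1), $\mu\ge r^{-2}$. For $(p,\omega)$ and $(q,\omega)$ active, we claim that
$$
e^{-\mathrm ik(\omega_p\cdot u-\omega_q\cdot v)}\,\psi_p(X_p(u))\,K^{r,\omega}(X_p(u),X_q(v))\,\psi_q(X_q(v)) \tag{4.3}
$$
has frequency $\mu$ in $(u,v)$.

The cut-offs and the non-oscillatory factors in (3.1) have frequency $\lesssim r^{-2}+\ell^{-1}\lesssim\mu$. The same is true of $e^{\mathrm i(\kappa-k)|x-y|}$, since $|\kappa-k|\le\mu$. Up to a constant, the remaining phase is
$$
k\big(|x-y|-\omega\cdot(x-y)\big)+k(\omega\cdot n_p)h_p(u)-k(\omega\cdot n_q)h_q(v).
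$$
On the support, its first derivatives are $O(kr)$. Its derivatives of order $i\ge2$ are $O(kr^{1-i})$, and $kr^{1-i}\le\mu^{1+i/2}\le\mu^i$. This proves the claim.

By Lemma 3.3, the entries of $TK^{r,\omega}T^*$ may be discarded outside the windows
$$
|\xi-k\omega_p|\lesssim k^{1+4\delta}r,\qquad|\eta-k\omega_q|\lesssim k^{1+4\delta}r. \tag{4.4}
$$
Since $0\le1-|\omega_p|\le(\omega\cdot n_p)^2\lesssim r^2$, Part (i) follows.

*Step 3: quadrature.* Each entry in the windows (4.4) is the integral of a function of frequency $O(k^{1+4\delta}r)$. We replace it by the trapezoidal rule in $u$ and $v$, with a spacing that is comparable to $(k^{1+5\delta}r)^{-1}$ and divides $20\ell$. Each patch then has $\lessapprox(k\ell r)^{d-1}$ nodes. Counted over all active pairs, the number of nodes is
$$
\lessapprox\ell^{1-d}\,r^{2-d}\,(k\ell r)^{d-1}=k^{d-1}r. \tag{4.5}
$$
For each $\omega$, the discretised operator has three stages, separated by multiplication by weights:

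1. an FFT on each active patch, from the coefficients in its window to values at its nodes;
2. summation against $K^{r,\omega}(x,y)$, between the nodes of all active patches;
3. an FFT on each active patch, back to the coefficients in its window.

By (4.5), Stages 1 and 3 have total cost $\lessapprox k^{d-1}r$.

*Step 4: the summation.* Let $s_1:=k^{-3\delta}r$ and $s_2:=k^{-3\delta}r^2$. For each $\omega$, tile $\mathbb R^d$ by boxes, called *cells*, of length $s_1$ in the direction $\omega$ and width $s_2$ in the other directions. Sort the nodes into cells, and choose a base node in each nonempty cell.

Let $x_0$ be a base node, so that $|\omega\cdot n(x_0)|\lesssim r$. Use graph coordinates over $T_{x_0}\Gamma$, with all axes but the first orthogonal to $\omega$. The nodes in the cell satisfy $|u_1|\lesssim s_1$ and $|u_i|\lesssim s_2$ for $i\ge2$. Rescale this rectangle to $[-1,1]^{d-1}$.

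In the rescaled variables, the component of $x-x_0$ along $\omega$ is $O(s_1)$ and its component orthogonal to $\omega$ is $O(s_2)$, with all derivatives. For the second statement, note that the first axis contributes $O(s_1|\omega\cdot n(x_0)|)=O(s_2)$, and the graph function contributes $O(s_1^2)=O(s_2)$.

The kernel vanishes on a pair of cells unless their base nodes satisfy
$$
\frac r4\le|x_0-y_0|\le4r,\qquad\Big|\frac{x_0-y_0}{|x_0-y_0|}-\omega\Big|\le\frac r2 .
$$
Each cell has $\lessapprox1$ such partners. For such a pair, write
$$
x-y=rA\,\omega+r^2B,\qquad B\perp\omega .
$$
Then $A\ge1/10$, the functions $A,B$ are bounded, and all their derivatives in the rescaled variables are $O(k^{-3\delta})$. Moreover,
$$
k|x-y|=k\omega\cdot x-k\omega\cdot y+kr^3\,\frac{|B|^2}{A+(A^2+r^2|B|^2)^{1/2}} .
$$
The first two terms are absorbed into the source and target values. The third equals $\Lambda\Psi$, with $\Lambda=\max(1,kr^3)\lessapprox kr^3$ and $\Psi$ as in Lemma 3.4.

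The other factors of the kernel satisfy the hypothesis on $a_0$ in that lemma. For $b_\omega$ this holds because $(x-y)/|x-y|-\omega$ is $r$ times a function with bounded derivatives. For $e^{\mathrm i(\kappa-k)|x-y|}$ it holds because $|\kappa-k|\,rk^{-3\delta}\lesssim1$. A pair of cells thus costs $\lessapprox\nu+(kr^3)^{d-1}$, where $\nu$ is its number of nodes.

The terms $\nu$ sum to $\lessapprox k^{d-1}r$ by (4.5). To count the cells, cover $\Gamma$ by $O(s_2^{1-d})$ balls of radius $s_2$. Each ball contains nodes for $O(r^{2-d})$ directions, and meets $O(1)$ cells for each of them. The remaining terms therefore sum to
$$
\lessapprox r^{2(1-d)}\,r^{2-d}\,(kr^3)^{d-1}=k^{d-1}r .\qquad∎
$$

### 4.4 The reduced operator

By Lemma 4.1 we may define $G(\kappa):=F(\kappa)(I-N(\kappa))^{-1}$. It is holomorphic and polynomially bounded on $\mathcal D$, and
$$
I-2TK_\kappa T^*=(I-G(\kappa))(I-N(\kappa)). \tag{4.6}
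$$
Let $Q_j$ be the coordinate projection in $\mathcal H$ onto the indices with
$$
\big||\xi|-k\big|\le k^{1+6\delta}/\tau_j ,
$$
and let $V_j$ be its range. The width of this band exceeds the spacing of $\Xi$, so counting lattice points gives
$$
V_0\supset V_1\supset\dots\supset V_J,\qquad\dim V_j\lessapprox k^{d-1}/\tau_j .
$$
Put $\mathcal D_0:=\mathcal D$, and $\mathcal D_j:=\mathcal D\cap\{\operatorname{Im}\kappa\ge\tau_j/2\}$ for $j\ge1$.

**Theorem 4.4 (Damping confines the problem to a band).**

*(i) If $\kappa\in\mathcal D$ and $\operatorname{Im}\kappa>0$, then $\|(I-G(\kappa))^{-1}\|\lesssim k^c(1+1/\operatorname{Im}\kappa)^2$.*

*(ii) On $\mathcal D_j$, the operator $G-Q_jGQ_j$ is negligible. On $\mathcal D_J$, the operator $G$ is negligible.*

*(iii) Let $\kappa\in\mathcal D_j$ with $|\kappa-k|\le3k^\delta\tau_j$. After a precomputation of cost $\lessapprox k^{d-1}$, the operator $G(\kappa)$ can be applied to vectors in $V_j$, with output in $V_j$, at cost $\lessapprox k^{d-1}/\tau_j$.*

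*Proof.* (i) Since $T^*T=I$,
$$
(I-2TK_\kappa T^*)^{-1}=I+2TK_\kappa(I-2K_\kappa)^{-1}T^*.
$$
Now use (4.6) and Lemma 3.2.

(ii) If $\kappa\in\mathcal D_j$ and $r\ge k^\delta/\tau_j$, then $F^r$ is negligible, because $|e^{\mathrm i\kappa|x-y|}|\le\exp(-k^\delta/4)$ on the support of its kernel. (When $j=0$ there are no such $r$.) When $j=J$ this covers every $r\ge\ell$, by (4.1).

By Lemma 4.3(i), the remaining $F^r$ are supported, up to a negligible error, in rows and columns with $||\xi|-k|\lesssim k^{1+5\delta}/\tau_j$. By Lemma 4.1, any algebraic accuracy is achieved by replacing $(I-N)^{-1}$ with a fixed number of terms of its Neumann series. By Lemma 4.2, these terms change $|\xi|$ by $O(k^{1/3+6\delta})$. This is much smaller than $k^{1+6\delta}/\tau_j\ge k^{2/3+3\delta}$, and (ii) follows.

(iii) Precompute the entries of $N(\kappa)$ by Lemma 4.2. The truncated Neumann series then costs $\lessapprox k^{d-1}/\tau_j$ on $V_j$. Next apply each $F^r$ with $r<k^\delta/\tau_j$ by Lemma 4.3(ii), whose hypothesis holds. The costs sum to $\lessapprox k^{d-1}/\tau_j$, and the windows (4.4) lie in the band defining $V_j$. ∎

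## 5 New results about inverting the damped operators

We first check that solving an equation term by term in a power series amplifies errors only polynomially.

**Lemma 5.1.** *Let $A(z)=\sum A_iz^i$ be a series of operators with inverse $\sum C_iz^i$. Let $b(z)=\sum b_iz^i$ be a series of vectors, and write $A(z)^{-1}b(z)=\sum y_iz^i$. Suppose that $\sigma\ge1$, that $n_0\le k^\sigma$, and that $\|A_i\|,\|C_i\|,\|b_i\|\le k^\sigma$ for $i<n_0$. Compute $\tilde y_0,\dots,\tilde y_{n_0-1}$ from the recursion*
$$
y_i=A_0^{-1}\Big(b_i-\sum_{m=1}^iA_my_{i-m}\Big). \tag{5.1}
$$
*Suppose that each $b_i$ is known with error at most $\eta\le k^{-9\sigma}$, and that each operator is applied with error at most $\eta$ times the norm of its input. Then $\|\tilde y_i-y_i\|\lesssim k^{8\sigma}\eta$ for $i<n_0$.*

*Proof.* We have $\|y_i\|\le k^{3\sigma}$. Suppose inductively that $\|\tilde y_m\|\le2k^{3\sigma}$ for $m<i$. Then, for all $m\le i$, the residual $e_m:=\sum_{l\le m}A_l\tilde y_{m-l}-b_m$ has norm $\lesssim k^{6\sigma}\eta$. Since
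$$
\tilde y_i-y_i=\sum_{m\le i}C_me_{i-m},
$$
we obtain $\|\tilde y_i-y_i\|\lesssim k^{8\sigma}\eta$. This is at most $1$ for large $k$, which closes the induction. ∎

Taylor coefficients will be applied using values on the unit circle. If $\zeta=e^{2\pi\mathrm i/P}$ and $0\le i<P$, then
$$
\frac1P\sum_{l=0}^{P-1}\zeta^{-il}A(\zeta^l)=A_i+\sum_{m\ge1}A_{i+mP}. \tag{5.2}
$$

**Theorem 5.2.** *There exists $c$, depending only on $d$, with the following property. After a precomputation of cost $\lessapprox k^{d-1}$, for each $0\le j\le J$ the operator $(I-G(\kappa_j))^{-1}$ can be applied to vectors in $V_j$, with output in $V_j$ and to any fixed algebraic accuracy, at cost*
$$
t_j\lesssim k^{d-1+c\delta}\,\tau_j^{-1}(\log k)^{J-j}. \tag{5.3}
$$

*Proof.* We use downward induction on $j$. When $j=J$ the identity is a suitable routine, by Theorem 4.4(ii).

Let $j<J$, and let $b\in V_j$ have norm $1$. Put
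$$
\rho:=\tau_{j+1}-\tau_j/2,\qquad\kappa(z):=\kappa_{j+1}-\mathrm i\rho z,\qquad A(z):=I-G(\kappa(z)).
$$
For $|z|\le1$ we have $\kappa(z)\in\mathcal D_j$, $\operatorname{Im}\kappa(z)\ge\frac12$, and $|\kappa(z)-k|\le2k^\delta\tau_j$. Theorem 4.4(i) and Cauchy's estimate bound the Taylor coefficients of $A(z)^{-1}$ by a fixed power of $k$.

Now $\kappa_j=\kappa(z_0)$ for some $0<z_0\le1-k^{-\delta}/2$. Hence, with $A(z)^{-1}b=\sum y_iz^i$, the sum $\sum_{i<n_0}y_iz_0^i$ approximates $(I-G(\kappa_j))^{-1}b$ to any prescribed algebraic accuracy when
$$
n_0=\lceil C_1k^\delta\log k\rceil
$$
and $C_1$ is large enough. We compute the $y_i$ by (5.1), with all vectors in $V_j$.

*Applying $A_m$.* The function $A$ is polynomially bounded on $|z|\le\tau_{j+1}/\rho$, and this radius is at least $1+k^{-\delta}/2$. After increasing $C_1$, (5.2) with $P=n_0$ therefore gives $A_m$ to the required accuracy. The whole recursion needs $O(n_0^3)\lessapprox1$ applications of $G$, at $n_0$ fixed wavenumbers. By Theorem 4.4(iii), their total cost is $\lessapprox k^{d-1}/\tau_j$.

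*Applying $A_0^{-1}$.* By Theorem 4.4(i) and (ii),
$$
A_0^{-1}v=(I-Q_{j+1})v+(I-G(\kappa_{j+1}))^{-1}Q_{j+1}v
$$
up to a negligible multiple of $\|v\|$. This takes one call to the routine at level $j+1$, and $O(\dim V_j)$ further operations.

By Lemma 5.1, any algebraic accuracy at level $j$ follows from a higher algebraic accuracy of these routines. Since $J$ is independent of $k$, only finitely many such increases occur. We conclude that
$$
t_j\le n_0\,t_{j+1}+Ck^{d-1+c\delta}/\tau_j,
$$
with $c$ independent of $j$ and $\delta$. Because $n_0\lesssim k^\delta\log k$ and $\tau_{j+1}=k^\delta\tau_j$, this proves (5.3) with the same $c$ at every level.

All calls at a given level use the same wavenumbers. The precomputation in Theorem 4.4(iii) is thus done only $\lessapprox1$ times in total. ∎

## 6 Proofs of the main results

### 6.1 Proofs of Theorems 2.4 and 2.1

*Proof of Theorem 2.4(i).* Let $\kappa(z):=k+\mathrm i-\mathrm iz$, so that $\kappa(0)=\kappa_0$ and $\kappa(1)=k$. Define
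$$
A(z):=I-G(\kappa(z)),\qquad b(z):=-2TS_{\kappa(z)}g,\qquad y(z):=\big(I-N(\kappa(z))\big)TP_{\kappa(z)}g .
$$
By (1.1) and (4.6), $A(z)y(z)=b(z)$ for $|z|<1$.

*Convergence at $z=1$.* Choose $v\in H^2(\Omega^+)$, supported where $\chi=1$, with $\partial_n^+v=g$ and with polynomially bounded norm. Then
$$
P_\kappa g=\gamma^+\big(v+R(\kappa)(\Delta+\kappa^2)v\big).
$$
By Assumption 2.3 and elliptic regularity, $y$ is holomorphic and polynomially bounded on $|z|\le1+w$. Hence $\sum_{i<n_0}y_i$ approximates $y(1)$ to any prescribed algebraic accuracy when $n_0=\lceil C_2w^{-1}\log k\rceil$ and $C_2$ is large enough.

*The data.* By Lemma 3.3, $Tg$ is negligible outside $|\xi|\le k^{1+\delta}$. The trapezoidal rule and FFTs compute its remaining entries at cost $\lessapprox k^{d-1}$. For $|z|\le2$ we have $b(z)=-2TS_{\kappa(z)}T^*Tg$. Lemmas 4.2 and 4.3, applied to $S_\kappa$, show that $b(z)$ lies in $V_0$ up to a negligible error, and that it can be computed at cost $\lessapprox k^{d-1}$.

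*The recursion.* Both $A$ and $b$ are holomorphic and polynomially bounded on $|z|\le2$. Their coefficients of index at least $P:=\lceil C_3\log k\rceil$ can therefore be replaced by zero, and the others are obtained from (5.2). By Theorem 4.4(i),
$$
\|A(z)^{-1}\|\lesssim k^c(1-|z|)^{-2}\qquad\text{for }|z|<1.
$$
Cauchy's estimate then gives $\|C_i\|\lesssim k^c(i+1)^2$. Since $w\ge k^{-a}$, the number $n_0$ is polynomially bounded, and Lemma 5.1 applies. In particular, singularities of $(I-2K_\kappa)^{-1}$ on the real axis cause only polynomial amplification of errors.

Each of the $n_0$ steps of (5.1) uses $O(P^2)$ applications of $G$ on $V_0$, and one application of $(I-G(\kappa_0))^{-1}$. By Theorems 4.4(iii) and 5.2, the total cost is
$$
\lesssim w^{-1}k^{d-1+c\delta}(\log k)^{J+3},
$$
with $c$ depending only on $d$.

Finally, $P_kg=T^*(I-N(k))^{-1}y(1)$. We apply the truncated Neumann series for $(I-N(k))^{-1}$, at cost $\lessapprox k^{d-1}$, and return the resulting coefficients. Since $\|T^*\|=1$, the error bound in $\mathcal H$ gives the error bound in $L^2(\Gamma)$. Choosing $\delta$ with $c\delta<\varepsilon$ completes the proof. ∎

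*Proof of Theorem 2.4(ii).* Let $u(\kappa)$ be the sound-soft total field for the incident wave $u^I(\kappa)=e^{\mathrm i\kappa\hat a\cdot x}$. For $\operatorname{Im}\kappa>0$, Green's formula gives
$$
(I+2K'_\kappa)\partial_n^+u(\kappa)=2\partial_nu^I(\kappa).
$$
Let $\chi_1\in C_c^\infty(\mathbb R^d)$ equal $1$ near $\overline{\Omega^-}$ and be supported where $\chi=1$. With $v=(1-\chi_1)u^I(\kappa)$, we have $u(\kappa)=v+R(\kappa)(\Delta+\kappa^2)v$. Hence $\partial_n^+u(\kappa)$ is holomorphic and polynomially bounded on the disc of Assumption 2.3.

The results of §4 and §5 hold with $K_\kappa$ replaced by $-K'_\kappa$. The data $b(z)=2T\partial_nu^I(\kappa(z))$ are computed in the same way as $Tg$. The proof of Part (i) now applies. ∎

*Proof of Theorem 2.1.* By Theorem 3.1, Assumption 2.3 holds with $w=1$. Apply Theorem 2.4(i). ∎

### 6.2 Proof of Theorem 2.2

Choose $c_0>0$ so that $\operatorname{Re}\Phi_k(t)\gtrsim t^{2-d}$ for $0<t\le2c_0/k$. There are $\gtrsim k^{d-1}$ disjoint balls of radius $c_0/k$ centred on $\Gamma$.

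Suppose that, on the input $g=0$, an algorithm evaluates $g$ at fewer points than there are balls. Then some ball contains none of these points. Let $g_1\ge0$ be a standard bump function of height $1$ supported in that ball. Both $g_1$ and $-g_1$ are admissible if the $D_m$ are large enough, and the algorithm returns the same output for both.

On the ball, $\operatorname{Re}S_kg_1\gtrsim k^{-1}$, so that $\|S_kg_1\|_{L^2(\Gamma)}\gtrsim k^{-(d+1)/2}$. By (3.1), (3.2), and Schur's test, $\|K_k\|\lesssim k^{(d-1)/2}$. Equation (1.1) now gives $\|P_kg_1\|_{L^2(\Gamma)}\gtrsim k^{-d}$. Since $M>d$, for large $k$ the output cannot be within $k^{-M}$ of both $P_kg_1$ and $-P_kg_1$. ∎

## References

[AD] X. Antoine and M. Darbas, Generalized combined field integral equations for the iterative solution of the three-dimensional Helmholtz equation, *ESAIM: M2AN* 41 (2007).

[BH] A. Bamberger and T. Ha Duong, Formulation variationnelle espace-temps pour le calcul par potentiel retardé de la diffraction d'une onde acoustique (I), *Math. Methods Appl. Sci.* 8 (1986).

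[BSW] D. Baskin, E. A. Spence, and J. Wunsch, Sharp high-frequency estimates for the Helmholtz equation and applications to boundary integral equations, *SIAM J. Math. Anal.* 48 (2016).

[BLS] S. Börm, M. Lopez-Fernandez, and S. A. Sauter, Variable order, directional $\mathcal H^2$-matrices for Helmholtz problems with complex frequency, *IMA J. Numer. Anal.* 41 (2021).

[BT] Y. Boubendir and C. Turc, Wave-number estimates for regularized combined field boundary integral operators in acoustic scattering problems with Neumann boundary conditions, *IMA J. Numer. Anal.* 33 (2013).

[Bu] N. Burq, Smoothing effect for Schrödinger boundary value problems, *Duke Math. J.* 123 (2004).

[CDY] E. Candès, L. Demanet, and L. Ying, A fast butterfly algorithm for the computation of Fourier integral operators, *Multiscale Model. Simul.* 7 (2009).

[CGLS] S. N. Chandler-Wilde, I. G. Graham, S. Langdon, and E. A. Spence, Numerical-asymptotic boundary integral methods in high-frequency acoustic scattering, *Acta Numer.* 21 (2012).

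[EY1] B. Engquist and L. Ying, Fast directional multilevel algorithms for oscillatory kernels, *SIAM J. Sci. Comput.* 29 (2007).

[EY2] B. Engquist and L. Ying, Sweeping preconditioner for the Helmholtz equation: moving perfectly matched layers, *Multiscale Model. Simul.* 9 (2011).

[ESM] A. A. Ergin, B. Shanker, and E. Michielssen, Fast evaluation of three-dimensional transient wave fields using diagonal translation operators, *J. Comput. Phys.* 146 (1998).

[EVO] Y. A. Erlangga, C. Vuik, and C. W. Oosterlee, On a class of preconditioners for solving the Helmholtz equation, *Appl. Numer. Math.* 50 (2004).

[Ga] J. Galkowski, Distribution of resonances in scattering by thin barriers, *Mem. Amer. Math. Soc.* 259 (2019).

[GMS] J. Galkowski, P. Marchand, and E. A. Spence, High-frequency estimates on boundary integral operators for the Helmholtz exterior Neumann problem, arXiv:2109.06017.

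[GMuS] J. Galkowski, E. H. Müller, and E. A. Spence, Wavenumber-explicit analysis for the Helmholtz $h$-BEM: error estimates and iteration counts for the Dirichlet problem, *Numer. Math.* 142 (2019).

[GRS] J. Galkowski, M. Rachh, and E. A. Spence, Helmholtz boundary integral methods and the pollution effect, arXiv:2507.22797.

[HT] X. Han and M. Tacy, with an appendix by J. Galkowski, Sharp norm estimates of layer potentials and operators at high frequency, *J. Funct. Anal.* 269 (2015).

[Ik] M. Ikawa, Decay of solutions of the wave equation in the exterior of several convex bodies, *Ann. Inst. Fourier* 38 (1988).

[Lu] C. Lubich, On the multistep time discretization of linear initial-boundary value problems and their boundary integral equations, *Numer. Math.* 67 (1994).

[MGSS] P. Marchand, J. Galkowski, E. A. Spence, and A. Spence, Applying GMRES to the Helmholtz equation with strong trapping: how does the number of iterations depend on the frequency?, *Adv. Comput. Math.* 48 (2022).

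[MS] R. B. Melrose and J. Sjöstrand, Singularities of boundary value problems I, II, *Comm. Pure Appl. Math.* 31 (1978) and 35 (1982).

[MB] E. Michielssen and A. Boag, A multilevel matrix decomposition algorithm for analyzing scattering from large structures, *IEEE Trans. Antennas Propag.* 44 (1996).

[Ro] V. Rokhlin, Rapid solution of integral equations of scattering theory in two dimensions, *J. Comput. Phys.* 86 (1990).

[SSS] A. Seeger, C. D. Sogge, and E. M. Stein, Regularity properties of Fourier integral operators, *Ann. of Math.* 134 (1991).

[TZ] S.-H. Tang and M. Zworski, Resonance expansions of scattered waves, *Comm. Pure Appl. Math.* 53 (2000).

[Va] B. R. Vainberg, On the short wave asymptotic behaviour of solutions of stationary problems and the asymptotic behaviour as $t\to\infty$ of solutions of non-stationary problems, *Russian Math. Surveys* 30 (1975).
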